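\documentclass{amsart}
\usepackage{mathptmx, amssymb, enumerate, colonequals, url}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\to{\longrightarrow}
\def\mapsto{\longmapsto}
\def\tilde{\widetilde}
\def\bar{\overline}

\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\rank{\operatorname{rank}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Sym{\operatorname{Sym}}
\def\Spec{\operatorname{Spec}}
\def\Hilb{\operatorname{Hilb}}
\def\Mat{\operatorname{Mat}}

\def\fraka{\mathfrak{a}}
\def\frakm{\mathfrak{m}}
\def\frakn{\mathfrak{n}}
\def\frakp{\mathfrak{p}}
\def\frakq{\mathfrak{q}}
\def\frakr{\mathfrak{r}}

\def\FF{\mathbb{F}}
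\def\FFp{\mathbb{F}_{\!p}}
\def\FFbar{\overline{\mathbb{F}}_{\!p}}
\def\GG{\mathbb{G}}
\def\NN{\mathbb{N}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}

\def\calQ{\mathcal{Q}}
\def\calV{\mathcal{V}}
\def\id{\mathrm{id}}

\begin{document}
\title[Fields of definition and Frobenius representation type]{Fields of definition and Frobenius representation type\\ for invariant rings}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a finite subgroup of $\operatorname{GL}(V)$, for $V$ a finite rank vector space over a perfect field of characteristic $p>0$. We prove that $(\operatorname{Sym}V)^G$ has finite Frobenius representation type whenever the representation is defined over a finite field, answering a question of Hashimoto and Singh. If $G$ contains no pseudoreflections, this condition is also necessary. We then determine the reductive groups all of whose invariant rings have finite Frobenius representation type: over the algebraic closure of $\mathbb{F}_p$, they are precisely the groups whose identity component is a torus.
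\end{abstract}
\maketitle

\section{Introduction}
\label{section:introduction}

Finite Frobenius representation type (FFRT) was introduced by Smith and Van den Bergh~\cite{SVdB} in their work on differential operators in prime characteristic. A graded domain $R$ over a perfect field of characteristic $p>0$ has this property if only finitely many indecomposable modules occur, up to isomorphism and degree shift, as summands of the modules $R^{1/p^e}$ for $e\ge0$. One consequence is that each local cohomology module $H^i_\fraka(R)$ has finitely many associated primes; see~\cite{TT, DQ}.

Invariant rings of linearly reductive groups have FFRT by~\cite{SVdB}. Much less is known for other groups. Raedschelders, \v Spenko, and Van den Bergh~\cite{RSV2} established the property for the invariants of $\SL_2$ acting on $n$ copies of its standard representation, when $p\ge\max\{n-2,3\}$. For finite groups, the limiting behavior of $R^{1/p^e}$ was determined by Hashimoto and Symonds~\cite{HSy}. Hashimoto and Singh then proved that monomial representations give invariant rings with FFRT~\cite[Theorem~4.1]{HS}, and found a representation of $(\ZZ/3\ZZ)^2$ over $\bar{\FF_3(t)}$ that does not~\cite[Theorem~3.1]{HS}. They left open whether FFRT holds for every representation of a finite group over $\FFbar$.

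We show that it does. Say that a representation $V$ of a finite group, over a field $k$, is \emph{defined over a finite field} if $\bar{k}\otimes_kV$ has a basis in which the group acts by matrices with entries in $\FFbar$. This is automatic when $k$ is algebraic over $\FFp$.

\begin{theorem}
\label{theorem:intro:finite}
Let $V$ be a finite rank vector space over a perfect field of characteristic $p>0$, and $G$ a finite subgroup of $\GL(V)$. If $V$ is defined over a finite field, then $(\Sym V)^G$ has FFRT. The converse holds if $G$ contains no pseudoreflections.
\end{theorem}

This is part of Theorem~\ref{theorem:finite}. A monomial representation is a direct sum of modules induced from characters, and is therefore defined over a finite field. Thus both theorems of Hashimoto and Singh are special cases. Over a perfect field algebraic over $\FFp$, it also follows that the local cohomology modules of every modular invariant ring have finitely many associated primes.

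The converse can fail when $G$ contains pseudoreflections, see Example~\ref{example:reflections}, and we have no exact criterion for such groups when $V$ is not defined over a finite field. We do prove, with no hypothesis on $G$ or on the field of definition, that the indecomposable summands in question have bounded rank.

The example in~\cite{HS} involves a disconnected group and a transcendental parameter. Our second result shows that FFRT also fails for connected groups over $\FFbar$, and identifies the reductive groups for which it never fails. Reductive groups are smooth, but need not be connected; $G^0$ denotes the identity component.

\begin{theorem}
\label{theorem:intro:reductive}
Let $G$ be a reductive group over an algebraically closed field $k$ of characteristic $p>0$. The following are equivalent:
\begin{enumerate}[\quad\rm(1)]
\item The ring $(\Sym V)^G$ has FFRT for each finite rank rational $G$-module $V$.
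\item The group $G^0$ is a torus, and either $k=\FFbar$ or the Sylow $p$-subgroups of $G/G^0$ are cyclic.
\end{enumerate}
\end{theorem}

In particular, for each prime $p$, the group $\SL_2$ over $\FFbar$ has an invariant ring without FFRT. The representation that we construct depends on $p$, so it does not bear on the conjecture in~\cite[\S1.4]{RSV1}, which concerns the reductions of a fixed characteristic zero representation modulo large primes.

The closest precedent for the first assertion of Theorem~\ref{theorem:intro:finite} is the theorem of Karagueuzian and Symonds~\cite{KS} that, over a finite field, $\Sym V$ has finitely many indecomposable summands as a $kG$-module. From their work we take the idea of descending along a flag fixed by a Sylow subgroup, using orbit products of linear forms. We do not use their theorem, since we need decompositions that are also linear over the ring of $p^e$-th powers; we obtain these by working with diagrams of quotient rings. The converse in Theorem~\ref{theorem:intro:finite} is the argument of~\cite[\S3]{HS} combined with Lang's theorem.

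Background material is gathered in \S\ref{section:preliminaries}. The decomposition theorem for diagrams is proved in \S\ref{section:diagrams}, and applied to finite groups in \S\ref{section:finite}. Theorem~\ref{theorem:intro:reductive} is the subject of \S\ref{section:reductive}.

\section{Preliminaries}
\label{section:preliminaries}

Throughout, $k$ is a perfect field of characteristic $p>0$, and $q$ stands for $p^e$.

\subsection*{Frobenius twist}
A \emph{graded ring} is a finitely generated $\NN$-graded commutative $k$-algebra $R$ with ${[R]}_0=k$. Graded modules are $\QQ$-graded, and the finitely generated ones satisfy the Krull-Schmidt theorem.

For an $R$-module $M$, write ${}^eM=\{{}^em\mid m\in M\}$ for the same abelian group with the action $r\cdot{}^em={}^e(r^qm)$. If $M$ is graded, set $\deg{}^em\colonequals(\deg m)/q$; if a group acts on $M$, set $g({}^em)\colonequals{}^e(gm)$. The functor ${}^e(-)$ is exact. On representations of a group over $k$, it is the autoequivalence that replaces matrix entries by their $q$-th roots.

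\subsection*{The FFRT property}
A graded ring $R$ has \emph{FFRT} if there are finitely many finitely generated graded modules such that each ${}^eR$ is a finite direct sum of their degree shifts. It makes no difference if the isomorphisms are allowed to be ungraded~\cite[Lemma~2.1]{HS}.

\begin{lemma}
\label{lemma:permanence}
Let $R$ be a graded ring.
\begin{enumerate}[\quad\rm(1)]
\item If $R$ is a graded subring of a graded ring $R'$ with FFRT, and is a direct summand of $R'$ as a graded $R$-module, then $R$ has FFRT.
\item Let $K$ be a perfect extension field of $k$. If $R$ has FFRT, so does $K\otimes_kR$. The converse holds if $K$ is algebraic over $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) is~\cite[Proposition~3.1.6]{SVdB}; it does not require $R'$ to be finite over $R$.

For (2), the map $a\otimes{}^er\mapsto{}^e(a^q\otimes r)$ identifies $K\otimes_k{}^eR$ with ${}^e(K\otimes_kR)$, which gives the first statement. Suppose $K$ is algebraic. Let $N$ and $N'$ be finitely generated indecomposable graded $R$-modules that have a common nonzero graded summand after extending scalars to $K$. They then have one over a finite extension of $k$, and restricting scalars gives $N\cong N'$ by the Krull-Schmidt theorem. Hence infinitely many summands of the modules ${}^eR$, distinct up to shift, would produce infinitely many over $K$.
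\end{proof}

\subsection*{Fields of definition}
We use the following standard consequence of Lang's theorem.

\begin{lemma}
\label{lemma:lang}
Suppose $k$ is algebraically closed. A finite rank representation $V$ of a finite group $G$ is defined over a finite field if and only if ${}^eV\cong V$ for some $e\ge1$.
\end{lemma}

\begin{proof}
Necessity is clear. Write $\rho(g)$ for the matrix of $g$, and $X^{(q)}$ for the matrix of $q$-th powers of the entries of $X$. If ${}^eV\cong V$, there is an invertible matrix $B$ with $\rho(g)^{(q)}=B^{-1}\rho(g)B$ for all $g$. By Lang's theorem~\cite[Theorem~10.1]{St}, one has $B=C\,(C^{(q)})^{-1}$ for some invertible $C$. The matrices $C^{-1}\rho(g)C$ then have entries in $\FF_q$.
\end{proof}

\subsection*{Equivariant modules}
Let $G$ be a finite subgroup of $\GL(V)$, and $S\colonequals\Sym V$. A graded \emph{$(G,S)$-module} is a graded $S$-module with a degree-preserving action of $G$ such that $g(sm)=(gs)(gm)$. An element $g$ is a \emph{pseudoreflection} if $1-g$ has rank one on $V$. The following is~\cite[Lemma~2.2]{HS}.

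\begin{lemma}
\label{lemma:equivalence}
If $G$ contains no pseudoreflections, then $M\mapsto M^G$ is an equivalence from the category of finitely generated graded $(G,S)$-modules that are reflexive over $S$ to the category of finitely generated graded reflexive $S^G$-modules.
\end{lemma}

\subsection*{Rank varieties}
This subsection is needed only in \S\ref{section:reductive}. Let $K$ be an algebraically closed field of characteristic $p$, and $E=\langle g_1,\dots,g_r\rangle$ an elementary abelian group of order $p^r$. For $a\in K^r$, the element $z_a\colonequals\sum_ja_j(g_j-1)$ of $KE$ satisfies $z_a^p=0$. Carlson's \emph{rank variety}~\cite{Ca} of a finite rank $KE$-module $C$ is
\[
\calV(C)\colonequals\{0\}\cup\{a\in K^r\smallsetminus\{0\}\mid C\text{ is not free over }K[z_a]\}.
\]
Freeness means that $z_a^{p-1}$ has rank $(\rank_KC)/p$ on $C$, which is an upper bound for its rank, so $\calV(C)$ is closed. Dade's lemma states that $\calV(C)=\{0\}$ only if $C$ is free over $KE$; see~\cite{Da} or~\cite[\S5.8]{Be}.

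The next three properties follow from the definition. One has $\calV(C\oplus C')=\calV(C)\cup\calV(C')$. If $C$ has a finite filtration whose quotients are all isomorphic to $C'$, then $\calV(C)\subseteq\calV(C')$. Lastly,
\[
\calV({}^eC)\ =\ \{a\in K^r\mid(a_1^q,\dots,a_r^q)\in\calV(C)\}.
\]

\section{Frobenius twists of diagrams}
\label{section:diagrams}

In this section, $G$ is a finite $p$-subgroup of $\GL(V)$, and $S\colonequals\Sym V$. Fix a basis $x_1,\dots,x_n$ of $V$ such that
\[
gx_i-x_i\ \in\ kx_1+\dots+kx_{i-1}\qquad\text{for all }g\in G\text{ and all }i.
\]

The \emph{admissible} ideals of $S$ form the smallest family that contains $0$, $S$, and the principal ideals generated by linear forms, and is closed under finite sums, products, and intersections. They are homogeneous.

Let $\Pi$ be a finite poset on which $G$ acts by order-preserving maps. A \emph{$\Pi$-diagram} $M$ consists of the following data:
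\begin{enumerate}[\quad\rm(a)]
\item a functor $\alpha\mapsto M_\alpha$ from $\Pi$ to graded $S$-modules and degree-preserving maps;
\item a $(G,S)$-module structure on $\bigoplus_\alpha M_\alpha$ such that $g(M_\alpha)=M_{g\alpha}$, and such that $G$ commutes with the maps in (a).
\end{enumerate}
Morphisms are families of degree-preserving $S$-linear maps that respect (a) and (b). Direct sums, fiber products, shifts, and ${}^e(-)$ are formed termwise. A diagram has \emph{level $m$} if each $M_\alpha$ is finitely generated over $k[x_1,\dots,x_m]$.

A diagram is \emph{admissible} if $M_\alpha=S/I_\alpha$, with the natural maps, for admissible ideals $I_\alpha$ such that $g(I_\alpha)=I_{g\alpha}$, and $I_\alpha\subseteq I_\beta$ whenever $\alpha\le\beta$. The case that we need is $M=S$, with $\Pi$ a single point; the other diagrams arise in the induction.

\begin{theorem}
\label{theorem:diagrams}
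Let $M$ be an admissible $\Pi$-diagram of level $m$. There exist an integer $\ell$ and, for all $e\gg0$, $\Pi$-diagrams $N_{1,e},\dots,N_{\ell,e}$ of level $m$, such that:
\begin{enumerate}[\quad\rm(1)]
\item The diagram ${}^eM$ is a finite direct sum of degree shifts of $N_{1,e},\dots,N_{\ell,e}$.
\item For each $i$ and $\alpha$, the Hilbert series of ${(N_{i,e})}_\alpha$ is independent of $e$.
\item If $k$ is finite, the diagrams $N_{i,e}$ lie in finitely many isomorphism classes.
\end{enumerate}
\end{theorem}

We prove this by expressing ${}^eM$ in terms of ${}^eM'$, for an admissible diagram $M'$ of level $m-1$, by means of two functors that do not depend on $e$.

For a nonzero $v\in V^*$ and an ideal $I$ of $S$, set
\[
A_v\colonequals\Sym(\ker v),\qquad\frakp_v\colonequals(\ker v)S,\qquad I^v\colonequals IS_{\frakp_v}\cap S.
\]
The ideal $I^v$ is the intersection of those primary components of $I$ whose radicals lie in $\frakp_v$. Note that $g(A_v)=A_{gv}$ and $g(I^v)=(gI)^{gv}$ for $g\in G$.

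\begin{lemma}
\label{lemma:admissible}
Let $I$ be an admissible ideal.
\begin{enumerate}[\quad\rm(1)]
\item Each associated prime of $S/I$ is generated by linear forms.
\item For each nonzero $v\in V^*$, the ideal $I^v$ is admissible, and is extended from $A_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an expression for $I$ in terms of sums, products, and intersections. Given a prime $\frakq$, put $U\colonequals\frakq\cap V$. In the expression for $I$, replace each ideal $\lambda S$ with $\lambda\in V\smallsetminus U$ by $S$, and call the resulting admissible ideal $I'$.

Flat extension commutes with the three operations. Hence $I'S_\frakq=IS_\frakq$, and $I'$ is extended from a homogeneous ideal of $\Sym U$. Since $S$ is a polynomial ring over $\Sym U$, the associated primes of $S/I'$ are extended from homogeneous primes of $\Sym U$, so they are contained in $US\subseteq\frakq$.

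If $\frakq$ is associated to $S/I$, then it is associated to $S/I'$, so $\frakq=US$. This proves (1). For (2), take $\frakq=\frakp_v$. Then $U=\ker v$, and all associated primes of $S/I'$ lie in $\frakp_v$, so $I'=I'S_{\frakp_v}\cap S=I^v$.
\end{proof}

For the next three lemmas, fix an admissible $\Pi$-diagram $M=(S/I_\alpha)_\alpha$ of level $m\ge1$. Let $\calQ$ be the finite set of primes associated to some $S/I_\alpha$. For $\frakq\in\calQ$, let $Z(\frakq)$ be the subspace of $V^*$ on which the linear forms in $\frakq$ vanish. Since $S/\frakq$ is finite over $k[x_1,\dots,x_m]$, a point of $Z(\frakq)$ is determined by its values on $x_1,\dots,x_m$. Thus $Z(\frakq)$ contains at most one point of the $G$-stable set
\[
Y\colonequals\{v\in V^*\mid v(x_1)=\dots=v(x_{m-1})=0,\ v(x_m)=1\}.
\]
It follows that $\Sigma\colonequals\bigcup_{\frakq\in\calQ}Z(\frakq)\cap Y$ is a finite $G$-stable set, possibly empty. For $v\in\Sigma$, the ring $A_v$ contains $x_1,\dots,x_{m-1}$, and $S=A_v[x_m]$. By Lemma~\ref{lemma:admissible}, the ring $S/I_\alpha^v$ is a polynomial ring in $x_m$ over $A_v/(I_\alpha^v\cap A_v)$.

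Define a $\Pi$-diagram $\tilde M$ by
\[
\tilde M_\alpha\colonequals\bigoplus_{v\in\Sigma}S/I_\alpha^v,
\]
and let $\iota\colon M\to\tilde M$ be the natural map.

\begin{lemma}
\label{lemma:f}
There is a $G$-invariant polynomial $f$ that annihilates the kernel and cokernel of $\iota$, has degree a power of $p$, and is a product of linear forms of the type $x_m+\lambda$ with $\lambda\in kx_1+\dots+kx_{m-1}$.
\end{lemma}

\begin{proof}
If a subspace $Z$ of $V^*$ does not meet $Y$, then $x_m$ vanishes at each point of $Z$ at which $x_1,\dots,x_{m-1}$ vanish. Hence some form $x_m+\lambda$ of the stated type vanishes on $Z$. Choose such a $\lambda$ for each subspace $Z(\frakq)\cap Z(\frakq')$ that does not meet $Y$, where $\frakq,\frakq'\in\calQ$ may be equal.

Let $\Lambda$ be the additive group generated by the $G$-orbits of these elements $\lambda$ and of the elements $gx_m-x_m$ for $g\in G$. It is a finite $p$-group. The polynomial
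\[
f_0\colonequals\prod_{\lambda\in\Lambda}(x_m+\lambda)
\]
is $G$-invariant, and lies in $\frakq+\frakq'$ whenever $Z(\frakq)\cap Z(\frakq')\cap Y$ is empty.

Now invert $f_0$. A primary component of $I_\alpha$ whose radical $\frakq$ has $Z(\frakq)\cap Y=\emptyset$ becomes the unit ideal, so $I_\alpha$ becomes equal to $\bigcap_{v\in\Sigma}I_\alpha^v$. Let $v\ne v'$ be points of $\Sigma$. A prime containing $I_\alpha^v+I_\alpha^{v'}$ contains some $\frakq+\frakq'$ with $Z(\frakq)\cap Y=\{v\}$ and $Z(\frakq')\cap Y=\{v'\}$, and hence contains $f_0$. Thus the ideals $I_\alpha^v$ become pairwise comaximal. By the Chinese remainder theorem, $\iota$ becomes an isomorphism. Take $f\colonequals f_0^{p^s}$ with $s$ large.
\end{proof}

Set $h\colonequals f^p$ and $d\colonequals\deg h$, so that $d$ is a power of $p$. Define
\[
J_\alpha\colonequals I_\alpha+f^{p-1}\bigcap_{v\in\Sigma}(I_\alpha^v+fS).
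\]
These ideals are admissible, and
\[
I_\alpha+hS\ \subseteq\ J_\alpha\ \subseteq\ I_\alpha^v+hS\qquad\text{for each }v\in\Sigma.
\]

Order the set $\{*\}\sqcup\Sigma$ by declaring $*<v$ for $v\in\Sigma$, with no other relations, and let $G$ fix $*$. Put $\Pi'\colonequals\Pi\times(\{*\}\sqcup\Sigma)$ with the product order. Then
\[
M'_{\alpha,*}\colonequals S/J_\alpha,\qquad M'_{\alpha,v}\colonequals S/(I_\alpha^v+hS)
\]
is an admissible $\Pi'$-diagram. It has level $m-1$, since its terms are quotients of the modules $M_\alpha/hM_\alpha$, and $h$ is monic in $x_m$ with coefficients in $k[x_1,\dots,x_{m-1}]$.

\begin{lemma}
\label{lemma:square}
For each $\alpha$, the natural map from $M_\alpha$ to the fiber product of
\[
\tilde M_\alpha\ \to\ \tilde M_\alpha/h\tilde M_\alpha\ \longleftarrow\ S/J_\alpha
\]
is an isomorphism.
\end{lemma}

\begin{proof}
It suffices to show that $\iota$ maps $J_\alpha/I_\alpha$ bijectively onto $h\tilde M_\alpha$. By definition,
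\[
J_\alpha/I_\alpha\ =\ f^{p-1}\,\iota^{-1}(f\tilde M_\alpha).
\]
The image of $\iota$ contains $f\tilde M_\alpha$, so $\iota(J_\alpha/I_\alpha)=f^p\tilde M_\alpha=h\tilde M_\alpha$.

Suppose $\iota(f^{p-1}u)=0$ for some $u\in M_\alpha$. Being monic in $x_m$, the polynomial $f$ is a nonzerodivisor on $\tilde M_\alpha$, so $\iota(u)=0$. Since $f$ annihilates the kernel of $\iota$, we get $f^{p-1}u=0$.
\end{proof}

We now define the two functors. A $\Pi'$-diagram $D$ of level $m-1$ determines $\Pi$-diagrams $D^\circ$, $\bar D$, and $\Psi(D)$, with terms
\[
D^\circ_\alpha\colonequals D_{\alpha,*},\qquad
\bar D_\alpha\colonequals\bigoplus_{v\in\Sigma}D_{\alpha,v},\qquad
\Psi(D)_\alpha\colonequals\bigoplus_{v\in\Sigma}S\otimes_{A_v}D_{\alpha,v}.
\]
In the last of these, $S$ acts on the left factor, and $g(s\otimes u)\colonequals gs\otimes gu$. Multiplication gives a surjection $\Psi(D)\to\bar D$, and the maps of the diagram $D$ give $D^\circ\to\bar D$. Set
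\[
\Phi(D)\colonequals\Psi(D)\times_{\bar D}D^\circ.
\]
The functors $\Phi$ and $\Psi$ are additive and commute with degree shifts. Since $S=A_v[x_m]$, their values have level $m$, and the Hilbert series are
\begin{equation}
\label{equation:hilbert}
\Hilb\Psi(D)_\alpha=\frac{1}{1-t}\Hilb\bar D_\alpha,\qquad
\Hilb\Phi(D)_\alpha=\Hilb D^\circ_\alpha+\frac{t}{1-t}\Hilb\bar D_\alpha.
\end{equation}

\begin{lemma}
\label{lemma:recursion}
For each $q=p^e\ge d$, there is an isomorphism of $\Pi$-diagrams
\[
{}^eM\ \cong\ \Phi({}^eM')\ \oplus\bigoplus_{1\le i<q/d}\Psi({}^eM')(-id/q).
\]
\end{lemma}

\begin{proof}
For $v\in\Sigma$, taking the remainder on division by $h$, with respect to $x_m$, gives a degree-preserving $A_v$-linear section
\[
\rho\colon S/(I_\alpha^v+hS)\ \to\ S/I_\alpha^v
\]
of the natural surjection. These sections are compatible with the maps for $\alpha\le\beta$. They also commute with $G$. Indeed, each $g\in G$ fixes $h$, takes $A_v$ to $A_{gv}$, and has $gx_m-x_m\in A_{gv}$. It therefore takes polynomials in $x_m$ of degree less than $d$ over $A_v$ to such polynomials over $A_{gv}$.

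For $0\le i<q/d$, we thus have a morphism of $\Pi$-diagrams
\[
\theta_i\colon\Psi({}^eM')(-id/q)\ \to\ {}^e\tilde M,\qquad
s\otimes{}^eu\ \mapsto\ {}^e\big(s^qh^i\rho(u)\big).
\]
We claim that the sum of the $\theta_i$ is an isomorphism. Fix $\alpha$ and $v$, and put $A\colonequals A_v/(I_\alpha^v\cap A_v)$. Then
\[
S\otimes_{A_v}{}^eM'_{\alpha,v}\ =\ \bigoplus_{j\ge0}x_m^j\otimes{}^eM'_{\alpha,v},
\]
and $M'_{\alpha,v}$ is $A$-free with basis $1,x_m,\dots,x_m^{d-1}$. So the claim is that the elements
\[
x_m^{qj}\,h^i\,x_m^l,\qquad\text{where }\ j\ge0,\quad0\le i<q/d,\quad0\le l<d,
\]
form an $A$-basis for $S/I_\alpha^v=A[x_m]$. This holds because they are monic in $x_m$ and, as $d$ divides $q$, each nonnegative integer occurs exactly once as a degree.

Put $D\colonequals{}^eM'$, so that $\bar D={}^e(\tilde M/h\tilde M)$. Applying the exact functor ${}^e(-)$ to Lemma~\ref{lemma:square} gives
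\[
{}^eM\ \cong\ {}^e\tilde M\times_{\bar D}D^\circ.
\]
The composition of $\theta_i$ with ${}^e\tilde M\to\bar D$ is zero for $i\ge1$, and is the multiplication map $\Psi(D)\to\bar D$ for $i=0$. The summands with $i\ge1$ therefore split off from the fiber product, and the remaining summand is $\Phi(D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:diagrams}]
We use induction on $m$, for all posets $\Pi$ at once.

Suppose $m=0$, so that each $M_\alpha$ has finite length. For $e\gg0$, the elements $x_1^q,\dots,x_n^q$ annihilate $M$, so $x_1,\dots,x_n$ annihilate ${}^eM$. Hence ${}^eM$ is the direct sum of its graded components. These are the twists of the finitely many nonzero components ${[M]}_j$. Take the diagrams $N_{i,e}$ to be these twists, placed in degree zero. The ranks of their terms do not depend on $e$, because $k$ is perfect. If $k$ has $p^c$ elements, then $N_{i,e+c}\cong N_{i,e}$.

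Suppose $m\ge1$. The inductive hypothesis for $M'$ provides diagrams $N'_{i,e}$ of level $m-1$. For $M$, take the diagrams
\[
\Phi(N'_{i,e})\qquad\text{and}\qquad\Psi(N'_{i,e}).
\]
Then (1) follows from Lemma~\ref{lemma:recursion}, and (2) from~\eqref{equation:hilbert}. Assertion (3) holds because $\Phi$ and $\Psi$ do not depend on $e$.
\end{proof}

\section{Invariant rings of finite groups}
\label{section:finite}

The following contains Theorem~\ref{theorem:intro:finite}.

\begin{theorem}
\label{theorem:finite}
Let $V$ be a finite rank vector space over a perfect field $k$ of characteristic $p>0$. Let $G$ be a finite subgroup of $\GL(V)$, and set $S\colonequals\Sym V$.
\begin{enumerate}[\quad\rm(1)]
\item The ranks of the indecomposable graded $S^G$-summands of ${}^e(S^G)$ are bounded independently of $e$.
\item If $V$ is defined over a finite field, then $S^G$ has FFRT.
\item If $S^G$ has FFRT and $G$ contains no pseudoreflections, then $V$ is defined over a finite field.
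\end{enumerate}
\end{theorem}

\begin{proof}
Let $P$ be a Sylow $p$-subgroup of $G$. Apply Theorem~\ref{theorem:diagrams} to the group $P$, with $\Pi$ a single point and $M=S$. For $e\gg0$, it expresses ${}^eS$ as a direct sum of shifts of graded $(P,S)$-modules $N_{i,e}$. Taking $P$-invariants, ${}^e(S^P)$ is a direct sum of shifts of the modules ${(N_{i,e})}^P$, which are finitely generated over $S^G$.

Averaging over $G/P$ shows that $S^G$ is a graded direct summand of $S^P$. Hence each indecomposable graded summand of ${}^e(S^G)$ is, up to shift, an $S^G$-summand of some ${(N_{i,e})}^P$. The rank of ${(N_{i,e})}^P$ over $S^G$ is at most $|G|\rank_SN_{i,e}$, and this number is determined by the Hilbert series of $N_{i,e}$. The finitely many small values of $e$ contribute finitely many summands, so (1) follows.

If $k$ is finite, the modules $N_{i,e}$ lie in finitely many isomorphism classes, so $S^G$ has FFRT. In the general case of (2), there is a representation $V_0$ over a finite field $\FF$ with $\bar k\otimes_kV\cong\bar k\otimes_\FF V_0$. Then
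\[
\bar k\otimes_kS^G\ \cong\ \bar k\otimes_\FF(\Sym V_0)^G,
\]
and two applications of Lemma~\ref{lemma:permanence}\,(2) show that $S^G$ has FFRT.

For (3), we may assume that $k$ is algebraically closed, by the same lemma. The module ${}^eS$ is $S$-free, and $({}^eS)^G={}^e(S^G)$. By Lemma~\ref{lemma:equivalence}, the $(G,S)$-modules ${}^eS$ have finitely many indecomposable summands up to shift. Let $\frakm$ be the homogeneous maximal ideal of $S$. The $kG$-modules ${}^eS/\frakm\,{}^eS$ then involve only finitely many indecomposables.

For $e\ge1$, the component of ${}^eS/\frakm\,{}^eS$ of degree $1/q$ is ${}^eV$. The modules ${}^eV$ all have the same rank, so two of them are isomorphic. Since the twist is an autoequivalence, ${}^eV\cong V$ for some $e\ge1$, and Lemma~\ref{lemma:lang} applies.
\end{proof}

\begin{remark}
The proof of (2) applies equally to $(S/I)^G$, where $k$ is finite and $I$ is a $G$-stable admissible ideal. With $G$ trivial, it shows that the reduced coordinate ring of any finite union of linear subspaces over a finite field has FFRT. Stanley-Reisner rings are the case of coordinate subspaces.
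\end{remark}

\begin{example}
Let $k$ be a perfect field of characteristic $3$, and $\alpha\in k\smallsetminus\FF_3$. Let $G$ be generated by
\[
\begin{bmatrix}1&1&0\\0&1&1\\0&0&1\end{bmatrix}
\qquad\text{and}\qquad
\begin{bmatrix}1&\alpha&0\\0&1&\alpha\\0&0&1\end{bmatrix}.
\]
This group contains no pseudoreflections; see~\cite[Lemma~3.2]{HS}. The generators $\sigma$, $\tau$ satisfy $\tau-1=\alpha(\sigma-1)$, so the representation is defined over a finite field precisely when $\alpha$ is algebraic over $\FF_3$. By Theorem~\ref{theorem:finite}, this is also precisely when $k[x_1,x_2,x_3]^G$ has FFRT. The transcendental case is the example of Hashimoto and Singh.
\end{example}

\begin{example}
\label{example:reflections}
Suppose $t\in k$ is transcendental over $\FFp$. Let $U(t)$ be the representation of $G=\langle\sigma,\tau\rangle\cong(\ZZ/p\ZZ)^2$ given by
\[
\sigma\mapsto\begin{bmatrix}1&1\\0&1\end{bmatrix},\qquad
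\tau\mapsto\begin{bmatrix}1&t\\0&1\end{bmatrix}.
\]
It is indecomposable, and the relation $\tau-1=t(\sigma-1)$ shows that the twists ${}^eU(t)=U(t^{1/q})$ are pairwise nonisomorphic, even over $\bar k$. Thus $U(t)$ is not defined over a finite field. Its invariant ring is nonetheless the polynomial ring generated by $x_1$ and the orbit product of $x_2$, and so has FFRT. The hypothesis on pseudoreflections in Theorem~\ref{theorem:finite}\,(3) therefore cannot be omitted.
\end{example}

\section{Invariant rings of reductive groups}
\label{section:reductive}

In this section, $k$ is algebraically closed. The remaining ingredient for Theorem~\ref{theorem:intro:reductive} is:

\begin{theorem}
\label{theorem:nontorus}
Let $G$ be a reductive group over $k$ such that $G^0$ is not a torus. Then there is a finite rank rational $G$-module $V$ such that $(\Sym V)^G$ does not have FFRT.
\end{theorem}

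The idea is that $G$ contains elementary abelian subgroups that vary in families. After a field extension, a generic member of such a family supplies the transcendental parameters that obstruct FFRT.

Fix a closed embedding $G\subseteq\SL_n$, and a root homomorphism $u\colon\GG_a\to G$, which is injective. Let $L$ be the Steinberg module for $\SL_n$, that is, the simple module of highest weight $(p-1)\rho$, where $\rho$ is the half sum of the positive roots. We need only that $L$ is a nonzero rational $\SL_n$-module whose restriction to $\SL_n(\FFp)$ is projective; see~\cite[Chapter~9]{Hu}.

Choose $r$ with $p^r>\rank_kL$, and let $K$ be the algebraic closure of the rational function field $k(t_1,\dots,t_r)$. The elements $g_j\colonequals u(t_j)$ generate an elementary abelian subgroup $E$ of $G(K)$, of order $p^r$. Write $L_K\colonequals K\otimes_kL$, viewed as a $KE$-module.

\begin{lemma}
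\label{lemma:varieties}
There are infinitely many distinct sets among the varieties $\calV({}^eL_K)$, for $e\ge1$.
\end{lemma}

\begin{proof}
We first show that $\calV(L_K)$ contains no nonzero point $a$ of $k^r$. The element $u(1)$ has order $p$, and is conjugate in $\SL_n(k)$ to its Jordan form, which lies in $\SL_n(\FFp)$. Thus $L$ is free over the group algebra of $\langle u(1)\rangle$.

Choose $j$ with $a_j\ne0$. The matrix of $z_a$ has entries in $k[t_1,\dots,t_r]$. Setting $t_j=1$, and $t_i=0$ for $i\ne j$, specializes it to the matrix of $a_j(u(1)-1)$, whose $(p-1)$-st power has rank $(\rank_kL)/p$. Rank does not increase under specialization, so $L_K$ is free over $K[z_a]$, as claimed.

Suppose the lemma is false. Then, for some $q>1$, the bijection $a\mapsto(a_1^q,\dots,a_r^q)$ maps $\calV(L_K)$ onto itself. The ideal of $\calV(L_K)$ is then preserved by raising coefficients to the $q$-th power, so its reduced Gr\"obner basis has coefficients in $\FF_q$.

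Since $0<\rank_kL<|E|$, the module $L_K$ is not free over $KE$, and Dade's lemma gives $\calV(L_K)\ne\{0\}$. By the Nullstellensatz, $\calV(L_K)$ has a nonzero point with coordinates in $\FFbar\subseteq k$. This contradicts the claim above.
\end{proof}

\begin{lemma}
\label{lemma:W}
There is a finite rank rational $G$-module $W$ over $k$ with the following properties:
\begin{enumerate}[\quad\rm(1)]
\item Some point $w\in K\otimes_kW$ is fixed by $E$, and is annihilated by no nonzero element of the Lie algebra of $G_K$.
\item There are relatively prime polynomials $\delta_1,\delta_2\in k[W]^G$ such that the maps
\[
\Spec k[W]_{\delta_i}\ \to\ \Spec{(k[W]^G)}_{\delta_i}
\]
are principal $G$-bundles.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ act on its coordinate ring by right translation. Choose $K$-algebra generators $f_1,\dots,f_s$ for $K[G]^E$. Since $k[G]$ is a union of finite rank submodules, there is such a submodule $W_0$ with $f_1,\dots,f_s\in K\otimes_kW_0$. Set
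\[
W\colonequals W_0^{\oplus s}\oplus\Mat_n(k)\oplus\Mat_n(k),\qquad w\colonequals(f_1,\dots,f_s,0,0),
\]
where $G$ acts on the matrices by left multiplication.

The point $w$ is fixed by $E$. An element of the Lie algebra that annihilates $w$ acts on $K[G]$ as a derivation that vanishes on $K[G]^E$. Since $E$ acts freely, $K[G]$ is \'etale over $K[G]^E$, so the element is zero. This proves (1).

Let $\delta_1$ and $\delta_2$ be the determinants of the two matrices. The open set $\delta_i\ne0$ has the form $\GL_n\times W'$ for a $G$-module $W'$. The map $\GL_n\to G\backslash\GL_n$ is a principal $G$-bundle, and its base is affine since $G$ is reductive~\cite{Ri}. By descent, $\GL_n\times W'$ is a principal $G$-bundle over the associated vector bundle; see~\cite[I.5.14]{Ja}. That vector bundle is affine, so it is the spectrum of the ring of invariants. This proves (2).
\end{proof}

The use of Frobenius kernels in the next proof follows~\cite[\S1.3]{RSV1}.

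\begin{proof}[Proof of Theorem~\ref{theorem:nontorus}]
Take $V\colonequals W^*\oplus\End_k(L)$, and suppose that $(\Sym V)^G$ has FFRT. By Lemma~\ref{lemma:permanence}\,(2), so does its extension to $K$. We work over $K$ from now on, and write $G$ and $L$ for $G_K$ and $L_K$. Set
\[
A\colonequals K[W],\qquad M\colonequals\End_K(L),\qquad R\colonequals(A\otimes_K\Sym M)^G.
\]
Grading by the degree in $M$ gives $R=\bigoplus_{i\ge0}R_i$, with $R_0=A^G$ and $R_1=(A\otimes_KM)^G$.

Put $\frakr\colonequals\bigoplus_{i\ge1}R_i$. For $e\ge1$, the ideal $\frakr^{[q]}$ lies in degrees at least $2$, so ${}^eR_1$ is an $R_0$-summand of ${}^eR/\frakr\,{}^eR={}^e(R/\frakr^{[q]})$. Since $R$ has FFRT, there is therefore a finitely generated $R_0$-module $N$ such that each ${}^eR_1$, for $e\ge1$, is a summand of a finite direct sum of copies of $N$.

Let $\frakn$ be the maximal ideal of $A$ corresponding to $w$. For a finitely generated $R_0$-module $X$, set
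\[
\Theta(X)\colonequals{(A\otimes_{R_0}X)}^{\vee\vee}\otimes_AA/\frakn,\qquad\text{where }(-)^\vee\colonequals\Hom_A(-,A).
\]
The group $E$ acts on $A$, fixing $R_0$ and preserving $\frakn$. Hence $\Theta$ is an additive functor to finite rank $KE$-modules. Each $\Theta({}^eR_1)$ is a direct sum of copies of the finitely many indecomposable summands of $\Theta(N)$. Consequently, there are only finitely many varieties $\calV(\Theta({}^eR_1))$. We shall contradict Lemma~\ref{lemma:varieties} by proving that
\begin{equation}
\label{equation:goal}
\calV\big(\Theta({}^eR_1)\big)\ =\ \calV({}^eL)\qquad\text{for each }e\ge1.
\end{equation}

We first compute $\Theta({}^eR_1)$. Let $G_e$ be the $e$-th Frobenius kernel of $G$. It is normal in $G$, and acts trivially on the subring $A^q$ of $q$-th powers. Set
\[
B\colonequals(A\otimes_KM)^{G_e}.
\]
This is the kernel of an $A^q$-linear map $A\otimes_KM\to A\otimes_KM\otimes_KK[G_e]$ between finitely generated free $A^q$-modules, so ${}^eB$ is a reflexive $A$-module. Consider the $E$-equivariant map
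\[
\mu\colon A\otimes_{R_0}{}^eR_1\ \to\ {}^eB,\qquad a\otimes{}^eb\ \mapsto\ {}^e(a^qb).
\]
In other notation, $\mu$ is the multiplication map $A^q\otimes_{R_0^q}R_1\to B$.

After inverting $\delta_i^q$, the map $\Spec A^q\to\Spec R_0^q$ is the Frobenius twist of the bundle in Lemma~\ref{lemma:W}\,(2), so it is a principal bundle for $G/G_e$. The $A^q$-module $B$ is equivariant for $G/G_e$, with invariants $R_1$. By faithfully flat descent, $\mu$ becomes an isomorphism after inverting either $\delta_i$. The ideal $(\delta_1,\delta_2)$ has height two, so $\mu$ identifies ${}^eB$ with the double dual of its source. Thus
\[
\Theta({}^eR_1)\ \cong\ {}^eC,\qquad\text{where }C\colonequals B/\frakn_0B\ \text{ and }\ \frakn_0\colonequals\frakn\cap A^q.
\]
To prove~\eqref{equation:goal}, it now suffices to show that $\calV(C)=\calV(L)$.

Set $A'\colonequals A^{G_e}$ and $\frakn'\colonequals\frakn\cap A'$. By Lemma~\ref{lemma:W}\,(1), the Lie algebra of $G$ has zero stabilizer at each point of a neighborhood of $w$. An infinitesimal group scheme with zero Lie algebra is trivial, so $G_e$ acts freely on this neighborhood. Descent for free actions of finite group schemes~\cite[\S12, Theorem~1]{Mu} shows that, after localizing at $\frakn'$, the ring $A$ is faithfully flat over $A'$, and
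\[
A\otimes_{A'}B\ \to\ A\otimes_KM
\]
is an isomorphism. Hence $B$ is flat over $A'$ at $\frakn'$, and evaluation at $w$ is an isomorphism of $KE$-modules $B/\frakn'B\cong M$.

The ring $A'/\frakn_0A'$ is artinian and local. Since $E$ is a $p$-group, the filtration of this ring by powers of its maximal ideal can be refined to a filtration by $E$-stable ideals whose quotients are trivial $KE$-modules of rank one. Tensoring with $B$ gives a filtration of $C$ whose quotients are isomorphic to $M$. In turn, $M=L\otimes_KL^*$ has a filtration with quotients $L$, as the composition factors of $L^*$ are trivial. Thus $\calV(C)\subseteq\calV(L)$.

For the reverse inclusion, the invariant element $1\otimes\id_L$ of $B$ and evaluation at $w$ give $KE$-linear maps $K\to C\to M$ whose composition sends $1$ to $\id_L$. The composition
\[
L\ \to\ C\otimes_KL\ \to\ \End_K(L)\otimes_KL\ \to\ L
\]
is then the identity, so $L$ is a summand of $C\otimes_KL$. The latter has a filtration with quotients $C$. Hence $\calV(L)\subseteq\calV(C\otimes_KL)\subseteq\calV(C)$, which proves~\eqref{equation:goal}.
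\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:intro:reductive}]
Assume (2), and write $T\colonequals G^0$ and $S\colonequals\Sym V$. Let $H$ be the preimage in $G$ of a Sylow $p$-subgroup of $G/T$. The group $T(k)$ is uniquely $p$-divisible, so $H^2(H/T,T(k))=0$. Hence $H=T\rtimes P$ for a finite $p$-group $P$.

As a $P$-module, $V$ is defined over a finite field. This is clear if $k=\FFbar$, and follows from the Jordan form if $P$ is cyclic. By Theorem~\ref{theorem:finite}\,(2), applied to the image of $P$ in $\GL(V)$, the ring $S^P$ has FFRT.

The projection of $S$ onto its weight zero part $S^T$ is $S^T$-linear and $P$-equivariant, so $S^H$ is a graded direct summand of $S^P$. Averaging over $G/H$ shows that $S^G$ is a graded direct summand of $S^H$. By Lemma~\ref{lemma:permanence}\,(1), the ring $S^G$ has FFRT.

Now assume that (2) fails. By Theorem~\ref{theorem:nontorus}, we may suppose that $G^0$ is a torus. Then $k$ contains an element $t$ transcendental over $\FFp$, and a Sylow $p$-subgroup $P$ of $G/G^0$ is not cyclic. Thus $P$ surjects onto $(\ZZ/p\ZZ)^2$, and the module $U(t)$ of Example~\ref{example:reflections} becomes a $P$-module. Let $V'$ be the induced $G/G^0$-module, and set $V\colonequals V'\oplus V'$.

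Each $1-g$ has even rank on $V$, so the image of $G$ in $\GL(V)$ is a finite group without pseudoreflections. The restriction of $V$ to $P$ has $U(t)$ as a summand. If ${}^eV\cong V$ for some $e\ge1$, this restriction would have the infinitely many nonisomorphic indecomposable summands $U(t^{1/q^i})$, for $i\ge0$, which is impossible. So $V$ is not defined over a finite field, and Theorem~\ref{theorem:finite}\,(3) shows that $(\Sym V)^G$ does not have FFRT.
\end{proof}

\begin{thebibliography}{RSV2}

\bibitem[Be]{Be}
D.~J.~Benson, \emph{Representations and cohomology II: Cohomology of groups and modules}, Cambridge Stud. Adv. Math.~\textbf{31}, Cambridge University Press, 1991.

\bibitem[Ca]{Ca}
J.~F.~Carlson, \emph{The varieties and the cohomology ring of a module}, J. Algebra~\textbf{85} (1983), 104--143.

\bibitem[Da]{Da}
E.~C.~Dade, \emph{Endo-permutation modules over $p$-groups, II}, Ann. of Math.~(2)~\textbf{108} (1978), 317--346.

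\bibitem[DQ]{DQ}
H.~Dao and P.~H.~Quy, \emph{On the associated primes of local cohomology}, arXiv:1602.00421.

\bibitem[HS]{HS}
M.~Hashimoto and A.~K.~Singh, \emph{Frobenius representation type for invariant rings of finite groups}, arXiv:2312.11786.

\bibitem[HSy]{HSy}
M.~Hashimoto and P.~Symonds, \emph{The asymptotic behavior of Frobenius direct images of rings of invariants}, Adv. Math.~\textbf{305} (2017), 144--164.

\bibitem[Hu]{Hu}
J.~E.~Humphreys, \emph{Modular representations of finite groups of Lie type}, London Math. Soc. Lecture Note Ser.~\textbf{326}, Cambridge University Press, 2006.

\bibitem[Ja]{Ja}
J.~C.~Jantzen, \emph{Representations of algebraic groups}, second edition, Math. Surveys Monogr.~\textbf{107}, American Mathematical Society, 2003.

\bibitem[KS]{KS}
D.~B.~Karagueuzian and P.~Symonds, \emph{The module structure of a group action on a polynomial ring: a finiteness theorem}, J. Amer. Math. Soc.~\textbf{20} (2007), 931--967.

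\bibitem[Mu]{Mu}
D.~Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem[RSV1]{RSV1}
T.~Raedschelders, \v S.~\v Spenko, and M.~Van den Bergh, \emph{The Frobenius morphism in invariant theory}, arXiv:1705.01832.

\bibitem[RSV2]{RSV2}
T.~Raedschelders, \v S.~\v Spenko, and M.~Van den Bergh, \emph{The Frobenius morphism in invariant theory II}, arXiv:1901.10956.

\bibitem[Ri]{Ri}
R.~W.~Richardson, \emph{Affine coset spaces of reductive algebraic groups}, Bull. London Math. Soc.~\textbf{9} (1977), 38--41.

\bibitem[SV]{SVdB}
K.~E.~Smith and M.~Van den Bergh, \emph{Simplicity of rings of differential operators in prime characteristic}, Proc. London Math. Soc.~(3)~\textbf{75} (1997), 32--62.

\bibitem[St]{St}
R.~Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc.~\textbf{80} (1968).

\bibitem[TT]{TT}
S.~Takagi and R.~Takahashi, \emph{$D$-modules over rings with finite $F$-representation type}, arXiv:0706.3842.

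\end{thebibliography}

\end{document}
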